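\documentclass[oneside,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\sphere}{\mathbb{S}}
\newcommand{\order}{\mathcal{O}}
\newcommand{\iw}{\mathcal{I}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\gr}{gr}
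\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{Exotic Picard groups at heights not divisible by $p-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The group $\kappa_n$ of exotic invertible $K(n)$-local spectra vanishes when $n^2 \le 2p-2$ and $p-1 \nmid n$. We prove that it is nonzero whenever $(n-1)^2 \ge 2p-2$ and $n < p-1$, so that the classical bound is sharp to within one height. For each $p \ge 37$ we also show that $\kappa_n \neq 0$ on a set of heights of positive density at which the Morava stabilizer group has no $p$-torsion.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Obstruction theory in the style of Toda and Goerss--Hopkins describes the spectra with a prescribed homology \cite{PV}. In $K(n)$-local homotopy theory, the most basic case is that of spectra with the Morava module of the sphere. These are invertible, and their equivalence classes form the \emph{exotic Picard group} $\kappa_n$ of Hopkins, Mahowald and Sadofsky \cite{HMS}. It is the part of the $K(n)$-local Picard group that algebra does not see.

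Let $E$ be Morava $E$-theory at an odd prime $p$ and let $\G$ be the Morava stabilizer group. The obstructions to a realization of $E_*$ being the sphere lie in the groups $H^{s+1}(\G; E_s)$, and the first one is a homomorphism
\[
\tau \colon \kappa_n \to H^{2p-1}(\G; E_{2p-2}).
\]
If $p-1 \nmid n$, then $\G$ has cohomological dimension $n^2$, and so $\kappa_n = 0$ when in addition $n^2 \le 2p-2$ \cite{HMS}. To our knowledge, every exotic element found so far occurs at a height divisible by $p-1$, where $\G$ has $p$-torsion. This leaves open the possibility that $\kappa_n = 0$ at all other heights.

In this paper we show that this is not so. Exotic elements appear almost as soon as the cohomological dimension allows.

\subsection{Exotic realizations of the unit}

Our main result is the following.

\begin{thm}[\ref{thm:main}]\label{intro:main}
Suppose that $n < p-1$ and $(n-1)^2 \ge 2p-2$. Then $\kappa_n \neq 0$. More precisely, the image of $\tau$ contains an $\F_p$-vector space whose dimension is at least the number of partitions of $2p-2$ into distinct odd parts of size at most $2n-3$.
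\end{thm}

Together with the vanishing theorem, this decides whether $\kappa_n$ is zero for all $n < p-1$, except for at most one height at each prime. The first new example is $\kappa_5$ at $p = 7$. If $2p-2$ is a square there is no exceptional height: at $p = 19$, the group $\kappa_n$ is zero for $n \le 6$ and nonzero for $7 \le n \le 17$. The theorem also shows that the number of generators of $\kappa_n$ is unbounded as $n$ and $p$ vary with $p-1 \nmid n$.

The phenomenon is not confined to heights below $p$.

\begin{thm}[\ref{thm:higher}]\label{intro:higher}
Let $m = \lceil \sqrt{2p-2} \rceil$. Suppose that $n$ is prime to $p$ and has a divisor $d$ with $4m-1 \le d \le p-2$. Then $\kappa_n \neq 0$.
\end{thm}

The interval for $d$ is nonempty for all $p \ge 37$, so that at these primes the heights with $p-1 \nmid n$ and $\kappa_n \ne 0$ include a set of positive density. We do not decide the height with $(n-1)^2 < 2p-2 < n^2$, nor the heights $n \ge p$ outside of Theorem \ref{intro:higher}.

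\subsection{Twisting and detection}

The exotic elements are twisted forms of the sphere. A class in the complex $K$-theory of $B\G$ determines a spherical fibration, and hence a twisted descent datum on $E$. If the class has leading term $x \in H^{2p-2}(\G; \Z_p)$, then the resulting spectrum has $\tau$-invariant $\alpha_1 x$, up to a unit, where $\alpha_1 \in H^1(\G; E_{2p-2})$ detects the first $p$-torsion element of the stable stems.

The problem is to show that such a product can be nonzero. When $n < p-1$, the ring $H^*(\G; \F_p)$ is exterior on classes $x_1, \ldots, x_n$ with $|x_i| = 2i-1$, and we prove the following.

\begin{thm}[\ref{thm:detection}, \ref{thm:main}]\label{intro:detection}
If $2 \le n < p-1$, then multiplication by $\alpha_1$ is injective as a map
\[
\Lambda(x_1, \ldots, x_{n-1}) \to H^{*+1}(\G; E_{2p-2}/p).
\]
\end{thm}

The idea is that the last generator $x_n$ is divisible by $\alpha_1$. On the first-order neighbourhood of the closed point of Lubin--Tate space, $\alpha_1$ becomes a class $\alpha$ with coefficients in the mod $p$ Dieudonn\'e module, which has rank $n$. We show that $x_n$ is a multiple of the determinant $\alpha^n$. As $x_1 \cdots x_n \neq 0$, the theorem follows.

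\subsection{Related work}

The group $\kappa_1$ was computed in \cite{HMS}, and $\kappa_2$ was computed at $p=3$ in \cite{GHMR} and at $p=2$ in \cite{BBGHPS}. Exotic elements are known at $p=2$ and every height \cite{HLS}, and when $n = p-1$ \cite{BGHS}. In the other direction, Culver and Zhang proved that $\kappa_3 = 0$ at $p=5$ \cite{CZ}. Pstr\k{a}gowski used Goerss--Hopkins theory to show that the Picard group is algebraic at large primes \cite{Ps}.

Twisting $E$ by a spherical fibration is the $J$-construction, which is applied to representations of finite quotients of $\G$ in \cite{BBGHPS}. We apply it to arbitrary classes in continuous $K$-theory.

The exterior structure of $H^*(\G; \F_p)$ is due to Kang and Salch for large $p$ \cite{KS} and to Dotto and Le Hung for $p > n+1$ \cite{DLH}. The reduction to the flag variety in \S\ref{sec:cohomology} is the idea of \cite{DLH}; we include a proof because we need to know the leading terms of the generators. Finally, the algebra in Theorem \ref{intro:detection} is the one which Hopkins' chromatic splitting conjecture predicts at height one \cite{Ho}. We do not use that conjecture.

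\subsection{Notation and conventions}

Throughout, $p$ is odd, $q = 2p-2$ and $n \ge 2$. We write $k = \F_{p^n}$ and $W = W(k)$. The spectrum $E$ is the Morava $E$-theory of the Honda formal group over $k$, we let $\fm \subseteq E_0$ be the maximal ideal, and $u \in E_{-2}$ is a generator. We have $\G = \order_D^\times \rtimes \Gal(k/\F_p)$, where
\[
\order_D = W\langle S\rangle / (S^n = p,\ Sa = a^{\mathrm{Frob}} S).
\]
Cohomology of profinite groups is continuous. We write $\sphere$ for the $p$-complete sphere and $\ell$ for the $p$-complete connective Adams summand. The class $\alpha_1 \in H^1(\G; E_q)$ is represented, up to a unit, by the cocycle $g \mapsto (g v_1 - v_1)/p$.

\section{Twisted spheres}\label{sec:twist}

In this section we construct exotic elements out of classes in the $\ell$-cohomology of $\G$, and we compute their $\tau$-invariants. There is no restriction on the height.

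\begin{defin}
Let $\Gamma$ be a profinite group and $Z$ a spectrum. We let $Z_\Gamma^\bullet$ be the $p$-completion of the cosimplicial spectrum $\varinjlim_U Z^{(\Gamma/U)^\bullet}$. Here $U$ runs through the open normal subgroups, and $Z^{(\Gamma/U)^\bullet}$ is the cobar construction of the trivial action. We write
\[
C(\Gamma; Z) = \Tot Z_\Gamma^\bullet, \qquad Z^j(B\Gamma) = \pi_{-j} C(\Gamma; Z).
\]
\end{defin}

If each $\pi_t Z$ is a finitely generated $\Z_p$-module, then $\pi_t Z_\Gamma^\bullet$ is the complex of continuous cochains. In this case there is an Atiyah--Hirzebruch spectral sequence starting from $H^*(\Gamma; \pi_* Z)$.

Let $E^\bullet = L_{K(n)} E^{\otimes \bullet + 1}$, so that $\pi_* E^\bullet$ is the complex of continuous cochains on $\G$ with values in $E_*$ \cite{DH}. Each $E^{hU}$ is a $\G/U$-Galois extension of $L_{K(n)}\sphere$ \cite{RoGalois}. Its Amitsur complex is therefore the cobar construction of the $\G/U$-action, and so receives a map from $\sphere^{(\G/U)^\bullet}$. Passing to the colimit and completing, we get a map of cosimplicial $\mathbf{E}_\infty$-rings
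\begin{equation}\label{eq:unit}
\sphere_\G^\bullet \to E^\bullet.
\end{equation}

The $K(n)$-local category satisfies descent along $E$ \cite[\S 10]{Ma}. Hence $\pi_0 \Tot bgl_1(E^\bullet)$ is the group of invertible $K(n)$-local spectra $X$ with $L_{K(n)}(E \otimes X) \simeq E$. It is computed by a spectral sequence with
\[
E_2^{s,1} = H^s(\G; E_0^\times), \qquad E_2^{s,t} = H^s(\G; E_{t-1}) \quad (t \ge 2).
\]
The image of $X$ in $E_2^{1,1}$ classifies its Morava module, so $\kappa_n$ is the subgroup of elements of filtration at least two.

\begin{lemma}\label{lem:tau}
Every element of $\kappa_n$ has filtration at least $q+1$, and no differential hits $E_2^{q+1,q+1}$. Thus, taking the leading term defines a homomorphism $\tau \colon \kappa_n \to H^{q+1}(\G; E_q)$.
\end{lemma}

\begin{proof}
The central subgroup $\mu_{p-1} \subseteq \G$ acts on $E_t$ by a nontrivial character unless $q \mid t$, so $H^*(\G; E_t) = 0$ for all other $t$. This gives the first claim. It also shows that a differential into $E^{q+1,q+1}$ has to start in $E^{0,1} = H^0(\G; E_0^\times)$. This group is $\Z_p^\times$ \cite[\S 1]{BG}, and its elements are permanent cycles because they come from the sphere.
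\end{proof}

\begin{prop}\label{prop:twist}
There is a homomorphism $\ell^q(B\G) \to \kappa_n$, written $\xi \mapsto X_\xi$, and a unit $\epsilon \in \Z_p^\times$ such that
\[
\tau(X_\xi) = \epsilon \, \alpha_1 x,
\]
where $x \in H^q(\G; \Z_p)$ is the image of $\xi$.
\end{prop}

\begin{proof}
The spectrum $\Sigma^q \ell$ is a summand of the $p$-completion of $bu$, so the complex $J$-homomorphism gives a map $\Sigma^q \ell \to bsl_1 \sphere$. The target is $q$-connective, has $\pi_{q+1} = 0$, and has $\pi_q = \Z/p$ generated by $\alpha_1$. The map is surjective on $\pi_q$. We define $X_\xi$ as the image of $\xi$ under
\[
C(\G; \Sigma^q \ell) \to C(\G; bsl_1 \sphere) \simeq \Tot bsl_1(\sphere_\G^\bullet) \to \Tot bgl_1(E^\bullet).
\]
This composite factors through $\Tot \tau_{\ge q}\, bgl_1(E^\bullet)$, and $\pi_q\, bgl_1(E^\bullet) = 0$. So $X_\xi$ lies in $\kappa_n$. Up to a unit, $\tau(X_\xi)$ is the image of the reduction of $x$ under the map $H^q(\G; \F_p) \to H^{q+1}(\G; E_q)$ induced by
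\[
\tau_{[q-1,q]}\, gl_1(\sphere_\G^\bullet) \to \tau_{[q-1,q]}\, gl_1(E^\bullet).
\]

For $j \ge 2$ there is an equivalence $\tau_{[j,2j-1]}\, gl_1 R \simeq \tau_{[j,2j-1]} R$ natural in the $\mathbf{E}_\infty$-ring $R$ \cite[\S 5]{MS}. We can therefore replace the map above by the truncation $\tau_{[q-1,q]}$ of \eqref{eq:unit}. The latter is a map of modules over $\tau_{\le 1}\sphere_\G^\bullet = \pi_0 \sphere_\G^\bullet$, so its totalization induces an $H^*(\G; \Z_p)$-linear map
\[
H^*(\G; \F_p) \to H^{*+1}(\G; E_q).
\]
The image of $1$ is the class detecting $\alpha_1 \in \pi_{q-1}\sphere$, and so the image of $x$ is $\alpha_1 x$.
\end{proof}

\section{Cohomology of hereditary orders}\label{sec:cohomology}

In this section we compute the cohomology of a class of groups which contains $\order_D^\times$ when $n < p-1$. The additional generality is only needed in \S\ref{sec:higher}.

Fix $2 \le N \le p-2$, and let $\iw_N \subseteq M_N(W)$ be the ring of matrices which are upper triangular modulo $p$.

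\begin{defin}
An \emph{order of type $(N,f)$} is a $\Z_p$-algebra $\order$ such that $\order \otimes_{\Z_p} W$ is isomorphic to a product of $f$ copies of $\iw_N$. We index the factors by $\sigma$. We write $\fr \subseteq \order$ for the radical, $\Gamma = \order^\times$ and $P = 1 + \fr$.
\end{defin}

\begin{example}\label{ex:orders}
If $d \mid n$, then the subring $W\langle S^{n/d}\rangle \subseteq \order_D$ has type $(d, n/d)$. It is the centralizer of the ring of integers $\order_K \subseteq W$ of the unramified extension of degree $n/d$, and the factors are indexed by the embeddings $\sigma \colon \order_K \to W$. The ring $\iw_N$, considered as a $\Z_p$-algebra, has type $(N, n)$.
\end{example}

We have $\fr^N = p\order$. As $1/N > 1/(p-1)$, giving the elements of $1 + \fr^j$ valuation at least $j/N$ makes $P$ into a $p$-valued group. By a theorem of Lazard \cite[III.2.3.3]{La}, the induced filtration on $k[[P]]$ has associated graded the enveloping algebra of the Lie algebra
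\[
\fa = \bigoplus_{j=1}^N \fr^j/\fr^{j+1} \otimes_{\F_p} k.
\]
Its bracket is induced by the commutator, and is zero on pairs with $j + j' > N$.

Dually, continuous cochains on $P$ with values in a finite filtered module $M$ have an increasing filtration, whose index we call the \emph{weight}. It gives a multiplicative, convergent spectral sequence
\begin{equation}\label{eq:lazard}
H^*(\fa; \gr M) \Rightarrow H^*(P; M),
\end{equation}
see \cite[V.2]{La} and \cite[\S 5]{SW}. We refer to the class in $H^*(\fa; \gr M)$ determined by a cocycle as its \emph{leading term}.

Let $T \subseteq B \subseteq \GL_N$ be the diagonal and upper triangular subgroups over $k$, with Lie algebras $\ft \subseteq \fb \subseteq \fg$. Let $U \subseteq B$ be the unipotent radical, with Lie algebra $\fu$. Then $\fa$ is a product of $f$ copies of
\[
\fa_N = \fu \ltimes \fg/\fu.
\]
Here $\fu$ is spanned by the elementary matrices $e_{ab}$ with $a < b$, and the abelian ideal $\fg/\fu$ by the matrices $p\, e_{ab}$ with $a \ge b$. We write $\xi_{ab} \in \fa_N^*$ for the dual basis. The weight of a $T$-invariant monomial in the $\xi_{ab}$ is its number of factors with $a \ge b$.

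Every character $(c_1, \ldots, c_N)$ of $T$ occurring in $\Lambda^* \fa_N^*$ is a sum of distinct roots, so that
\begin{equation}\label{eq:bound}
|c_a| \le N-1 < p-1 \quad \text{for all } a.
\end{equation}

\begin{lemma}\label{lem:borel}
Let $M = \Lambda^j (\fg/\fb)^*$. Then the restriction $H^*(B; M) \to H^*(\fu; M)^T$ is an isomorphism.
\end{lemma}

\begin{proof}
We use a subscript $1$ for Frobenius kernels. The spectral sequence of Friedlander and Parshall \cite{FP}, \cite[I.9]{Ja} takes the form
\[
S^a(\fu^*)^{(1)} \otimes H^b(\fu; M)^{T_1} \Rightarrow H^{2a+b}(B_1; M).
\]
By \eqref{eq:bound}, a character of $H^*(\fu; M)$ which is divisible by $p$ is zero. It follows that the characters of $H^*(B_1; M)$ are $p$ times sums of characters of $\fu^*$, and that its $T$-fixed part is $H^*(\fu; M)^T$.

The characters of the augmentation ideal of $k[U]$ are nonempty sums of characters of $\fu^*$. So the normalized cobar complex of $U/U_1$ with coefficients in $H^*(B_1; M)$ has no $T$-invariants in positive degree. Thus the Lyndon--Hochschild--Serre spectral sequence for $B_1 \subseteq B$ is concentrated on the edge, where it is $H^*(\fu; M)^T$.
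\end{proof}

\begin{lemma}\label{lem:lie}
The ring $H^*(\fa_N; k)^T$ is exterior on classes $z_1, \ldots, z_N$, where $z_i$ has degree $2i-1$ and weight $i$. These classes are fixed by the $W$-algebra automorphisms of $\iw_N$, and $z_N$ is represented by a unit multiple of
\[
\prod_{a=1}^N \xi_{a1} \prod_{b=2}^N \xi_{1b}.
\]
\end{lemma}

\begin{proof}
The subspace $\ft = \fb/\fu$ of $\fa_N$ is central, with quotient $\fu \ltimes \fg/\fb$. By Lemma \ref{lem:borel},
\[
H^*(\fa_N/\ft; k)^T \cong \bigoplus_j H^*(B; \Lambda^j(\fg/\fb)^*) \cong \bigoplus_j H^*\big(\GL_N; R\Gamma(\GL_N/B; \Omega^j)\big).
\]
By the projective bundle formula, the Hodge cohomology of the flag variety is $k[t_1, \ldots, t_N]/I$. Here $t_a \in H^1(\Omega^1)$ are the Chern classes of the tautological line bundles, and $I$ is generated by the elementary symmetric polynomials $c_1, \ldots, c_N$. The group $\GL_N$ acts trivially, and $H^*(\GL_N; k) = k$ by Kempf's vanishing theorem \cite[II.4]{Ja}. Hence $H^*(\fa_N/\ft; k)^T \cong k[t_1, \ldots, t_N]/I$.

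Consider the $T$-invariant part of the Hochschild--Serre spectral sequence of $\ft \subseteq \fa_N$. The transgression of $\xi_{aa} \in \ft^*$ is its image under the boundary map of
\[
0 \to (\fg/\fb)^* \to (\fg/\fu)^* \to \ft^* \to 0.
\]
This is the Atiyah sequence of the $T$-torsor $\GL_N/U \to \GL_N/B$, so $\xi_{aa}$ transgresses to $t_a$, up to a common sign. The $E_2$-page is therefore the Koszul complex computing
\[
\mathrm{Tor}^{k[t]}_*(k[t]/I, k) \cong \Lambda\big(I/(t_1, \ldots, t_N)I\big).
\]
The generators have fibre degree one, so they support no further differentials. We let $z_i$ be the class of weight $i$ corresponding to $c_i$. An automorphism of $\iw_N$ permutes the $\xi_{aa}$, and the $t_a$ in the same way, so it fixes $z_i$.

Finally, $d\xi_{11} = \pm \sum_{b \ge 2} \xi_{1b}\, \xi_{b1}$. The monomial in the statement is thus $\pm \xi_{11} (d\xi_{11})^{N-1}/(N-1)!$. It is a cocycle, and up to a unit it corresponds to the element $t_1^N \in I$. Since $t_1$ is a root of $\sum_i (-1)^i c_i X^{N-i}$, we have $t_1^N \equiv \pm c_N$ modulo $(t_1, \ldots, t_N) I$.
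\end{proof}

\begin{prop}\label{prop:exterior}
Let $\order$ be an order of type $(N,f)$. Then $H^*(\Gamma; \Z_p)$ is torsion-free, and $H^*(\Gamma; k)$ is an exterior algebra on classes
\[
x_{i,\sigma} \in H^{2i-1}(\Gamma; k), \qquad 1 \le i \le N.
\]
The class $x_{i,\sigma}$ is characterized by having weight $i$ and leading term the class $z_i$ of the factor $\sigma$.
\end{prop}

\begin{proof}
The group $\Gamma/P$ is a product of groups $\F_{p^e}^\times$. It has order prime to $p$, so $H^*(\Gamma; k) = H^*(P; k)^{\Gamma/P}$. It acts on $\fa$ through $T^f$, and a character of $T^f$ restricts to a factor $\F_{p^e}^\times$ as $y \mapsto y^{c_0 + c_1 p + \cdots + c_{e-1} p^{e-1}}$. Here each coordinate of the character occurs as exactly one $c_j$ for exactly one factor.

For the characters of $\Lambda^* \fa^*$, the bound \eqref{eq:bound} shows that this exponent has absolute value less than $p^e - 1$, and that it is zero only if all the $c_j$ are. So the $\Gamma/P$-invariants of $H^*(\fa; k)$ are the $T^f$-invariants. By Lemma \ref{lem:lie}, they form an exterior algebra of dimension $2^{Nf}$.

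On the other hand, $H^*(\Gamma; \Q_p)$ is the cohomology of the Lie algebra $\order[1/p]$ \cite[V.2.4.10]{La}. This is a form of $\mathfrak{gl}_N^f$, so its cohomology also has dimension $2^{Nf}$. It follows that the invariant part of \eqref{eq:lazard} collapses and that $H^*(\Gamma; \Z_p)$ has no torsion.

A product of $r$ generators of total degree $2i-1$ has weight $(2i-1+r)/2$. So $i$ is the lowest weight occurring in this degree, and each $z_i$ has a unique lift of weight $i$. The lifts have odd degree and generate the associated graded ring, so they are exterior generators.
\end{proof}

\section{The class \texorpdfstring{$\alpha_1$}{alpha 1}}\label{sec:alpha}

In this section we express $\alpha_1$ in terms of the Dieudonn\'e module, and we deduce that it divides the last generator of Proposition \ref{prop:exterior}.

Let $V$ be the covariant Dieudonn\'e module of the Honda formal group. It is free of rank $n$ over $W$ and carries a $W$-linear action of $\order_D$. The quotients of the chain $V \supseteq SV \supseteq \cdots \supseteq S^n V = pV$ are one-dimensional over $k$. Choose a generator $e_1$ of $S^{n-1}V/pV$ and lift it to an eigenvector for the Teichm\"uller units $k^\times \subseteq \order_D^\times$. For $g \in 1 + S\order_D$ we have $(g-1)e_1 \in pV$, and so
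\[
\alpha(g) = (g e_1 - e_1)/p
\]
defines a class $\alpha \in H^1(1 + S\order_D; V/p)$.

\begin{lemma}\label{lem:dieudonne}
Suppose that $p \ge 5$. There is a $k$-linear isomorphism
\[
E_q/(p, \fm^2) \cong V/p
\]
of $(1 + S\order_D)$-modules which takes $\alpha_1$ to a unit multiple of $\alpha$.
\end{lemma}

\begin{proof}
Let $R = E_0/\fm^3$ and let $F$ be the universal deformation over $R$, so that $\mathrm{Lie}(F) = E_{-2}/\fm^3$. The ideal $\fm R$ has nilpotent divided powers compatible with those of $p$. By Grothendieck--Messing theory \cite{Me}, the Dieudonn\'e crystal of $F$ takes the value $V \otimes_W R$, and its Hodge quotient gives an $\order_D^\times$-equivariant, $W$-linear map
\[
\Phi \colon V \to E_{-2}/\fm^3.
\]
The kernel of $\Phi$ modulo $\fm$ is $SV$; in particular, $\Phi(e_1) \equiv 0$ modulo $\fm$. Since $F$ is universal, its Kodaira--Spencer map is an isomorphism, which is to say that $\Phi$ induces an isomorphism $V/p \cong E_{-2}/(p, \fm^2)$. See also \cite{GH}.

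The Frobenius of $R/p$ factors through $k$. Hence, over $R/p$, the formal group $F^{(p)}$ is constant, and $u^p$ is a constant generator of its Lie algebra. For the same reason, the Verschiebung $F^{(p)} \to F$ induces a constant map of crystals, with image spanned by $e_1$. On Lie algebras it induces multiplication by $v_1$. After rescaling $e_1$ by a unit, we can therefore write
\[
v_1 = u^{-p}\,\Phi(e_1) + p r
\]
in $E_q/\fm^3$, for some $r$.

If $g \in 1 + S\order_D$, then $gu \in (1 + \fm)u$, and so $g u^{-p} \in (1 + \fm^2) u^{-p}$. It follows that $u^{-p}\Phi$ is an equivariant isomorphism $V/p \cong E_q/(p, \fm^2)$, and that
\[
g v_1 - v_1 \equiv p\,\big(u^{-p}\,\Phi(\alpha(g)) + gr - r\big) \pmod{\fm^3}.
\]
As $E_0$ is regular and $p \notin \fm^2$, we can divide by $p$ and obtain a congruence modulo $\fm^2$. This is the claim.
\end{proof}

Now let $d$ be a divisor of $n$ with $2 \le d \le p-2$. Let $\order = W\langle S^{n/d}\rangle$ be the order of Example \ref{ex:orders}, with associated groups $P \subseteq \Gamma \subseteq \order_D^\times$. The decomposition into eigenspaces for $\order_K$ is a splitting
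\begin{equation}\label{eq:splitting}
V = \bigoplus_\sigma V_\sigma
\end{equation}
of $\order$-modules. Each $V_\sigma$ has rank $d$ over $W$, and in a basis adapted to the chain $S^{jn/d} V_\sigma$ it is the standard module of the factor $\iw_d$ indexed by $\sigma$. The vector $e_1$ lies in one of the summands, say $V_{\sigma_0}$, where we can take it to be the first vector of such a basis $e_1, \ldots, e_d$.

\begin{thm}\label{thm:detection}
Let $y \in H^*(\Gamma; k)$ be a class with $x_{d,\sigma_0}\, y \neq 0$. Then $\alpha_1 y \neq 0$ in $H^{*+1}(\Gamma; E_q/p)$.
\end{thm}

\begin{proof}
Write $M = V_{\sigma_0}/p$. The restriction of $\alpha$ to $P$ takes values in this summand of $V/p$. By Lemma \ref{lem:dieudonne}, it is enough to show that $\alpha y \neq 0$ in $H^*(P; M)$.

Let $Q = M/ke_1$, and let $c \in H^1(P; Q^*)$ be the class of the extension
\[
0 \to k e_1 \to M \to Q \to 0.
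\]
The pro-$p$ group $P$ acts trivially on the lines $\Lambda^d M$ and $\Lambda^{d-1} Q^*$. Cup product followed by exterior multiplication thus gives a class
\[
w = \alpha^d\, c^{d-1} \in H^{2d-1}(P; k).
\]

We compute its leading term, giving $M$ and $Q$ the filtrations induced by the radical. The cocycle $\alpha$ records the first column of $g-1$ divided by $p$, and $c$ records the first row of $g-1$ to the right of the diagonal. Both are compatible with the filtrations, as the action of $W[[P]]$ on $V_{\sigma_0}$ is filtered. Up to sign, their leading terms are the homogeneous classes
\[
\sum_{a=1}^d \xi_{a1} \otimes e_a, \qquad \sum_{b=2}^d \xi_{1b} \otimes e_b^*
\]
of the factor $\sigma_0$. So $w$ has weight $d$ and leading term
\[
\pm\, d!\,(d-1)! \prod_{a=1}^d \xi_{a1} \prod_{b=2}^d \xi_{1b}.
\]
Since $d < p$, this is a unit multiple of $z_d$ by Lemma \ref{lem:lie}. By Proposition \ref{prop:exterior}, the average of $w$ over $\Gamma/P$ is a unit multiple of $x_{d,\sigma_0}$.

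If $\alpha y = 0$, then $wy = 0$. As $y$ is invariant, averaging gives $x_{d,\sigma_0}\, y = 0$, contrary to assumption.
\end{proof}

\section{Heights below \texorpdfstring{$p-1$}{p-1}}

In this section we prove Theorems \ref{intro:main} and \ref{intro:detection}. We start with the numerical input.

\begin{lemma}\label{lem:sums}
If $m^2 \ge q$, then $q$ is a sum of distinct elements of $\{1, 3, \ldots, 2m-1\}$.
\end{lemma}

\begin{proof}
For even $r \le m$, the sums of $r$ distinct elements are all the even numbers from $r^2$ to $r(2m-r)$. Let $r$ be the largest even number with $r^2 \le q$. We check that $q \le r(2m-r)$.

If $m = r$, then $q = r^2$. If $m = r+1$, then $q \le m^2 - 1 = r(2m-r)$ because $m$ is odd. Suppose that $m \ge r+2$. The number $q + 2 = 2p$ is not a square, so $q \le (r+2)^2 - 4 = r(r+4) \le r(2m-r)$.
\end{proof}

\begin{thm}\label{thm:main}
Let $2 \le n < p-1$.
\begin{enumerate}
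\item The ring $H^*(\G; \F_p)$ is exterior on classes $x_1, \ldots, x_n$ with $|x_i| = 2i-1$, and multiplication by $\alpha_1$ is injective as a map
\[
\Lambda(x_1, \ldots, x_{n-1}) \to H^{*+1}(\G; E_q/p).
\]
\item The image of $\tau$ contains $\alpha_1 H^q(\G; \Z_p)$. This is an $\F_p$-vector space of dimension at least the number of partitions of $q$ into distinct odd parts of size at most $2n-3$.
\item If $(n-1)^2 \ge q$, then $\kappa_n \neq 0$.
\end{enumerate}
\end{thm}

\begin{proof}
We apply Proposition \ref{prop:exterior} to $\order_D$, which has type $(n,1)$. The Galois group acts on $\order_D^\times$ by conjugation by powers of $S$. These are inner automorphisms of $\order_D[1/p]$, so they act trivially on $H^*(\order_D^\times; \Q_p)$, and hence on the torsion-free group $H^*(\order_D^\times; \Z_p)$. As $p \nmid n$, we get
\[
H^*(\G; \Z_p) \cong H^*(\order_D^\times; \Z_p).
\]
Thus $H^*(\G; \F_p)$ is exterior on one generator $x_i$ in each degree $2i-1$, $1 \le i \le n$.

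After extending scalars to $k$, the subalgebra generated by $x_1, \ldots, x_{n-1}$ is the one generated by the classes $x_{i,\sigma_0}$ with $i < n$. Multiplication by $x_{n,\sigma_0}$ is injective on it. Part (1) now follows from Theorem \ref{thm:detection} with $d = n$.

The Postnikov invariants of $\ell$ are torsion, and $H^*(\G; \Z_p)$ is torsion-free and vanishes above degree $n^2$. So the Atiyah--Hirzebruch spectral sequence for $\ell^*(B\G)$ collapses, and every class in $H^q(\G; \Z_p)$ lifts to $\ell^q(B\G)$. By Proposition \ref{prop:twist}, the image of $\tau$ contains $\alpha_1 H^q(\G; \Z_p)$. Every mod $p$ class lifts to an integral one, so by (1) the dimension of this space is at least that of the degree $q$ part of $\Lambda(x_1, \ldots, x_{n-1})$. This proves (2).

Part (3) follows from (2) and Lemma \ref{lem:sums} with $m = n-1$.
\end{proof}

\begin{example}
At $p = 7$ and $n = 5$ we have $q = 12 = 5 + 7$. There is an exotic invertible $K(5)$-local spectrum with $\tau$-invariant $\alpha_1 x_3 x_4 \in H^{13}(\G; E_{12})$.
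\end{example}

\section{Higher heights}\label{sec:higher}

In this section we prove Theorem \ref{intro:higher}. When $n \ge p-1$, the calculation of \S\ref{sec:cohomology} does not apply to $\G$. Instead, we obtain classes in $\ell^*(B\G)$ from algebraic $K$-theory, and we detect their product on a subgroup to which the calculation does apply.

We use the splitting
\[
K(\Z_p)^\wedge_p \simeq j \oplus \Sigma j \oplus \Sigma^3 ku
\]
of $p$-complete spectra, where $j$ is the connective image of $J$ spectrum \cite{BM}, \cite{HM}, \cite{RoK}. For each $1 \le i \le p-2$, it gives a map
\[
\varphi_i \colon K(\Z_p)^\wedge_p \to \Sigma^{2i-1}\ell
\]
which is surjective on $\pi_{2i-1}$. For $i = 1$ we use $\Sigma j \to \Sigma \ell$, and otherwise we project onto a summand of $\Sigma^3 ku$.

\begin{lemma}\label{lem:classes}
A continuous representation of a profinite group $\Gamma$ on a finite free $\Z_p$-module $L$ has classes $y_i(L) \in \ell^{2i-1}(B\Gamma)$ for $1 \le i \le p-2$. They are natural in $\Gamma$ and additive in $L$. On the underlying discrete group, their images in mod $p$ cohomology are the classes induced by $\varphi_i$.
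\end{lemma}

\begin{proof}
The action on $L/p^r$ factors through a finite quotient, so these actions determine a point of $\varprojlim_r C(\Gamma; K(\Z/p^r))$. It is enough to check that this limit is $C(\Gamma; K(\Z_p))$, as we can then apply $\varphi_i$.

By continuity, $K(\Z_p)/p^s \simeq \varprojlim_r K(\Z/p^r)/p^s$ \cite{Pa}, \cite{HM}. All of these spectra have finite homotopy groups. Hence on each Postnikov section the tower is pro-constant, and its limit is preserved by $C(\Gamma; -)$. This functor commutes with Postnikov towers and with $p$-completion, and the claim follows.
\end{proof}

We write $\bar y_i(L) \in H^{2i-1}(\Gamma; k)$ for the image of $y_i(L)$. Recall that $\iw_d$ is an order of type $(d,n)$, whose factors are indexed by the elements $\gamma \in \Gal(k/\F_p)$.

\begin{lemma}\label{lem:indecomposable}
Suppose that $p \nmid n$ and $4i-1 \le d \le p-2$. Then there is a $\lambda \in k^\times$ such that
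\[
\bar y_i(W^d) \equiv \lambda \sum_\gamma x_{i,\gamma}
\]
in $H^*(\iw_d^\times; k)$ modulo decomposables.
\end{lemma}

\begin{proof}
The Galois action on $\iw_d^\times$ preserves the isomorphism class of the $\Z_p$-representation $W^d$, and it permutes the classes $x_{i,\gamma}$ transitively. So the congruence holds for some $\lambda \in k$, and we have to show that $\bar y_i(W^d)$ is indecomposable.

The subgroup $\iw_d^\times \subseteq \GL_d(W)$ has index prime to $p$, so $H^*(\GL_d(W); \Z_p)$ is a summand of $H^*(\iw_d^\times; \Z_p)$. The two agree rationally and the latter is torsion-free, so they are equal. It is therefore enough to show that the class is indecomposable in the cohomology of the discrete group $\GL_d(W)$. By van der Kallen's stability theorem \cite{vdK}, this cohomology agrees with that of $B\GL(W)^+$ in degrees $t$ with $2t+1 \le d$, and in particular up to degree $2i-1$.

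On $B\GL(W)^+$, our class is induced by the transfer $K(W) \to K(\Z_p)$ followed by $\varphi_i$. The composite $K(\Z_p) \to K(W) \to K(\Z_p)$ is multiplication by $n$, which is prime to $p$. If $i = 1$, it follows that the class is nonzero on $K_1(W)$, and we are done. If $i \ge 2$, it follows that it is nonzero on some element of $K_{2i-1}(W; \Z/p)$. This element is represented by a map from the Moore space $S^{2i-2} \cup_p e^{2i-1}$, which is a suspension. All decomposable classes vanish on it.
\end{proof}

\begin{thm}\label{thm:higher}
Let $m = \lceil \sqrt{q}\, \rceil$. Suppose that $p \nmid n$ and that $n$ has a divisor $d$ with $4m-1 \le d \le p-2$. Then $\tau \neq 0$, and so $\kappa_n \neq 0$.
\end{thm}

\begin{proof}
Let $\G$ act on $L = \order_D$, with $\order_D^\times$ acting by left multiplication and the Galois group by ring automorphisms. By Lemma \ref{lem:sums}, we can choose $A \subseteq \{1, \ldots, m\}$ such that $\sum_{i \in A} (2i-1) = q$. Set
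\[
\xi = \prod_{i \in A} y_i(L) \in \ell^q(B\G).
\]
By Proposition \ref{prop:twist}, it is enough to show that $\alpha_1 \prod_{i \in A} \bar y_i(L)$ is nonzero on the group $\Gamma = W\langle S^{n/d}\rangle^\times$.

The $\order_D$-module $V$ is free of rank one. So by \eqref{eq:splitting}, the restriction of $L$ to $\Gamma$ is the sum of the $V_\sigma$. Each of these is pulled back from $W^d$ along a map of orders
\[
\rho_\sigma \colon W\langle S^{n/d}\rangle \to \iw_d.
\]
This map respects the radical filtrations. After tensoring with $W$, its component at $\gamma$ is the projection onto the factor $\gamma\sigma$ followed by an isomorphism. By Lemma \ref{lem:lie} and the characterization in Proposition \ref{prop:exterior}, we have $\rho_\sigma^* x_{i,\gamma} = x_{i,\gamma\sigma}$.

Every embedding of $\order_K$ is of the form $\gamma\sigma$ for exactly $n$ pairs $(\gamma, \sigma)$. Hence Lemma \ref{lem:indecomposable} gives, for each $i \le m$, a $\lambda_i \in k^\times$ such that
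\[
\bar y_i(L)|_\Gamma \equiv n \lambda_i \sum_\sigma x_{i,\sigma}
\]
modulo decomposables. In particular, these classes are indecomposable.

As $m < d$, the classes $\bar y_i(L)|_\Gamma$ for $i \in A$, together with $x_{d,\sigma_0}$, are indecomposables of distinct degrees in the exterior algebra $H^*(\Gamma; k)$. They are thus part of a system of exterior generators, and their product is nonzero. The result follows from Theorem \ref{thm:detection}.
\end{proof}

\begin{rem}
The inequality $4m-1 \le p-2$ holds for all $p \ge 37$. At these primes, the theorem applies to every multiple of $p-2$ which is prime to $p$. Those multiples which are not divisible by $p-1$ have positive density, and at these heights $\G$ has no $p$-torsion.
\end{rem}

\end{document}
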